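\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title{Generalized Moonshine for Conway's Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\Lambda}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\lab}{\langle}
\newcommand{\rab}{\rangle}
\newcommand{\vsn}{V^{s\natural}}
\newcommand{\vsnt}{V^{s\natural}_{\tw}}
\newcommand{\vfn}{V^{f\natural}}
\newcommand{\Co}{\textsl{Co}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Spin}{\operatorname{Spin}}
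\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{sthm}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Norton's generalized moonshine conjecture for Conway's group, the automorphism group of the Leech lattice. For every commuting pair of elements, the associated trace function on a twisted module for the Conway moonshine module is either constant or a principal modulus for a genus zero group. We determine which alternative occurs, and show that the modular group permutes these functions up to $24$th roots of unity. This solves a problem of Duncan and Mack-Crane, who treated the pairs whose first element is central.

The proof is uniform. It rests on a three-term identity for infinite products attached to the $D_{12}$ root lattice, which converts supersymmetry into the genus zero property. The same identity shows that the eta product of a commuting pair with a common fixed vector is an eigenform for the equivariant Hecke operators.
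\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finite group, and let $\tau$ be a point of the upper-half plane $\HH$. A principal $G$-bundle on the elliptic curve $\CC/(\ZZ\tau+\ZZ)$ is determined by its monodromies along two generators of the period lattice, and these form a commuting pair $(g,h)$ in $G$. The modular group changes the generators, so it acts both on $\HH$ and on commuting pairs. We write
\begin{gather}\label{eqn:action}
	\gamma\tau:=\frac{A\tau+B}{C\tau+D},\qquad
	(g,h)\gamma:=(g^Ah^C,g^Bh^D),\qquad
	\gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in\SL_2(\ZZ).
\end{gather}
A function of elliptic curves with $G$-bundles is thus a family of functions on $\HH$, indexed by commuting pairs, each invariant under some principal congruence group $\Gamma(M)$.

Now let $\Gamma<\SL_2(\RR)$ be commensurable with $\SL_2(\ZZ)$, and set $\wh{\HH}:=\HH\cup\QQ\cup\{\infty\}$. A holomorphic function on $\HH$ is a {\em principal modulus} for $\Gamma$ if it induces an isomorphism from $\Gamma\backslash\wh{\HH}$ to the Riemann sphere, and in that case $\Gamma$ has {\em genus zero}. A principal modulus is {\em normalized} if it has the form $q^{-1}+O(q)$, where $q:=\ex(\tau)$ and $\ex(x):=e^{2\pi\ii x}$.

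\subsection{Generalized Moonshine}

Monstrous moonshine, conjectured by Conway--Norton \cite{CN} and proved by Borcherds \cite{Bor92}, attaches a normalized principal modulus to each element of the monster. Norton \cite{Nor87,Nor01} proposed an extension to commuting pairs. According to his {\em generalized moonshine conjecture}, each $g$ in the monster determines a graded projective representation of its centralizer, and the graded traces $Z_{g,h}$ of lifts of the elements $h$ of that centralizer have the following properties.
\begin{itemize}
\item Up to a scalar, $Z_{g,h}$ depends only on the conjugacy class of $(g,h)$.
\item Up to a scalar, $Z_{g,h}(\gamma\tau)$ is $Z_{(g,h)\gamma}(\tau)$.
\item Each $Z_{g,h}$ is constant, or a principal modulus for a genus zero congruence group.
\item The normalized elliptic modular invariant arises only from the trivial pair.
\end{itemize}
The third property is the hard one. Carnahan \cite{Car1,Car4} established it, and so completed the proof of the conjecture, by building Borcherds--Kac--Moody algebras from the twisted modules of the moonshine module, following the strategy of Borcherds and H\"ohn \cite{Hoe}.

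Norton suggested two refinements (cf. \cite{Nor01} and \S1.1 of \cite{Car4}). The scalars should be $24$th roots of unity, and after a rational translation of $\tau$ the Fourier coefficients should lie in a compositum of quadratic fields. For the monster, the scalars attached to non-constant functions are shown to be roots of unity in \cite{Car51}.

\subsection{Conway Moonshine}

Let $\Co_0$ be the automorphism group of the Leech lattice $\LL$, and write $\{\pm e\}$ for its center. Duncan--Mack-Crane \cite{DMC}, building on \cite{Dun}, equipped a self-dual super vertex operator algebra $\vsn$ of central charge $12$ with a faithful action of $\Co_0$. Their main results, Theorems 4.9 and 4.10 of \cite{DMC}, concern the graded super traces $T^s_h$ and $T^s_{h,\tw}$ of $h\in\Co_0$ on $\vsn$ and on its canonically-twisted module $\vsnt$. They state that $T^s_h(2\tau)$ is a normalized principal modulus, and that $T^s_{h,\tw}$ is constant or a principal modulus according as $h$ does or does not fix a non-zero vector. The proofs reduce these functions to eta products, whose genus zero property had been checked class by class in \cite{CN,Que}. The formulation and proof of generalized moonshine for $\Co_0$ is posed as a problem in \S1.2 of \cite{DMC}, and we solve it here.

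The element $-e$ acts on $\vsn$ as the parity involution. For $g\in\Co_0$ let $\vsnt(g)$ denote the irreducible $(-g)$-twisted $\vsn$-module. It is a projective representation of the centralizer of $g$ (cf. \S\ref{sec:twisted}). Given $h$ in this centralizer, and a lift $\tilde h$ of finite order, set
\begin{gather}\label{eqn:Zgh}
	Z_{g,h}(\tau):=\str_{\vsnt(g)}\tilde h\,q^{L(0)-1/2}.
\end{gather}
With the natural lifts we have $Z_{-e,h}=T^s_h$ and $Z_{e,h}=T^s_{h,\tw}$. Replacing the super trace by the ordinary trace amounts to replacing $h$ by $-h$, so all the twisted trace functions of Conway moonshine are included in (\ref{eqn:Zgh}). Our main result is the following.

\begin{sthm}[{\bf\ref{thm:main}}]
The lifts $\tilde h$ can be chosen so that the following hold for every commuting pair $(g,h)$ in $\Co_0$.
\begin{enumerate}
\item The function $Z_{g,h}$ depends only on the conjugacy class of $(g,h)$.
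\item For $\gamma\in\SL_2(\ZZ)$ we have $Z_{g,h}(\gamma\tau)=\varepsilon Z_{(g,h)\gamma}(\tau)$ for some $\varepsilon$ with $\varepsilon^{24}=1$.
\item The function $Z_{g,h}$ is constant, or is a principal modulus for a genus zero group containing some $\Gamma(M)$.
\item The function $Z_{g,h}$ is a non-zero multiple of $T^s_e$ if and only if $(g,h)=(-e,e)$.
\end{enumerate}
\end{sthm}

Together with modular transformations, the results of \cite{DMC} give the third statement for the pairs that generate a cyclic subgroup of $\Co_0/\{\pm e\}$. Our argument treats all pairs at once, and does not use the computations of \cite{CN,Que}.

We also decide which functions are constant. Write $\det(1-xg)=\prod_{m>0}(1-x^m)^{k_m}$ for the action of $g$ on $\LL$, where $k_m\in\ZZ$, and define
\begin{gather}\label{eqn:E}
	\eta_g(\tau):=\prod_{m>0}\eta(m\tau)^{k_m},\qquad E(g):=\frac1{24}\sum_{m>0}\frac{k_m}{m}.
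\end{gather}

\begin{sthm}[{\bf\ref{thm:genuszero}}]
The function $Z_{g,h}$ is constant if $g$ and $h$ have a common non-zero fixed vector in $\LL$, or if $E(g^jh^k)=0$ for all coprime $j$ and $k$. In every other case it is a principal modulus for a genus zero group containing some $\Gamma(M)$, and $Z_{g,h}(\delta\tau)$ is a normalized principal modulus for some $\delta\in\GL_2^+(\QQ)$.
\end{sthm}

Theorem \ref{thm:main} includes the first of Norton's refinements. Toward the second, we show in Theorem \ref{thm:galois} that these normalized principal moduli can be taken to have coefficients in a compositum of quadratic fields. This confirms the second refinement whenever $Z_{g,h}$ has a pole at the infinite cusp. We do not prove it for the remaining pairs.

\subsection{Supersymmetry}

Harrison--Paquette--Volpato \cite{HPV} constructed a Borcherds--Kac--Moody superalgebra with an action of $\Co_0$, and derived or conjectured denominator identities for the functions $Z_{\pm e,h}$, in the hope of finding a conceptual proof of the genus zero property. We obtain such a proof without Lie algebras, from a single identity in which the Conway group does not appear.

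In \S\ref{sec:jacobi} we consider three Jacobi forms $Z$, $W$ and $F=Z-W$ for the lattice $D_{12}$. They are the super characters of the canonically-twisted modules for $\vsn$, for its supersymmetric relative $\vfn$, and for $24$ free fermions, respectively. Let $\Psi_\phi:=\exp(-\sum_{m>0}p^m\,\phi|V_m)$, where the $V_m$ are the index-raising Hecke operators. Apart from a leading factor this is a Borcherds product \cite{Bor95}, written in the manner of Gritsenko--Nikulin (cf. \cite{Gri}).

\begin{sthm}[{\bf\ref{thm:identity}}]
We have $\Psi_Z=\Psi_W-pF$.
\end{sthm}

A commuting pair in $\Co_0$ determines a torsion point at which $Z$ specializes to $Z_{g,h}$. At the same point $W$ specializes to a Witten index, which is independent of $\tau$, and the same is true of all the $W|V_m$. The identity then becomes a product formula for a difference $t(p)-Z_{g,h}(\tau)$. From this we deduce that all the poles of $Z_{g,h}$ are equivalent under its invariance group. The idea of deriving genus zero from product formulas and Hecke operators goes back to \cite{Bor92,CG,Car1}, and the equivalence of the poles is also the mechanism in the physical account of monstrous moonshine in \cite{PPV}.

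When $g$ and $h$ have a common fixed vector the specialization of $F$ vanishes, and its leading Taylor coefficient is an eta product of positive weight. We prove in Theorem \ref{thm:hecke} that this is an eigenform for all the equivariant Hecke operators. Eigenform properties of this kind were found case by case for single elements of $M_{24}$ and $\Co_0$ in \cite{DKM,Koi,Mar}, and for commuting pairs in $M_{24}$ by Mason \cite{Mas90}, who also studied a genus zero problem for such pairs \cite{Mas91}. Theorem \ref{thm:identity} shows that the multiplicativity of these eta products and the genus zero property of Conway moonshine have one source.

\subsection{Organization}

In \S\ref{sec:va} we describe the twisted modules and record the consequence of supersymmetry that we need. In \S\ref{sec:jacobi} we prove the three-term identity and discuss specialization to torsion points. The two are combined in \S\ref{sec:moon}, where the main results are proved.

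\section{Vertex Algebra}\label{sec:va}

We recall the Conway moonshine module in \S\ref{sec:module}, and consider its twisted modules in \S\ref{sec:twisted}. For the basic definitions we refer to \S2 of \cite{DMC}.

\subsection{The Conway Module}\label{sec:module}

Write $\lab\cdot\,,\cdot\rab$ for the standard bilinear form on $\CC^r$, and abbreviate $\lab z,z\rab$ to $z^2$. Let $D_r$ be the lattice of vectors in $\ZZ^r$ with even coordinate sum, and set $L:=D_{12}$. The non-trivial cosets of $L$ in its dual $L^*$ are the $L_x:=L+\lambda_x$, where
\begin{gather}
	\lambda_v:=(1,0,\dots,0),\quad
	\lambda_s:=\tfrac12(1,1,\dots,1),\quad
	\lambda_c:=\tfrac12(-1,1,\dots,1).
\end{gather}
All vectors in these three cosets have odd norm. The minimal norm is $1$ for $L_v$, and $3$ for $L_s$ and $L_c$.

If $X$ is a finite union of cosets of $L$ in $\QQ^{12}$, let $V_X$ be the sum of the Heisenberg Fock modules with momenta in $X$. For $z\in\CC^{12}$ the operator $z(0)$ acts as $\lab\lambda,z\rab$ on the summand with momentum $\lambda$. Setting $y^\lambda:=\ex(\lab\lambda,z\rab)$, we have
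\begin{gather}\label{eqn:char}
	\tr_{V_X}\ex(z(0))q^{L(0)-1/2}=\frac1{\eta(\tau)^{12}}\sum_{\lambda\in X}q^{\lambda^2/2}y^\lambda.
\end{gather}

According to \S4.1 of \cite{DMC} we may identify
\begin{gather}
	\vsn=V_L\oplus V_{L_c},\qquad \vsnt=V_{L_s}\oplus V_{L_v},\qquad \vfn=V_L\oplus V_{L_s},
\end{gather}
where the even part is written first. Both $\vsn$ and $\vfn$ are lattice super vertex operator algebras of self-dual lattices. Set $\fa:=\LL\otimes_\ZZ\CC$. The group $\Spin(\fa)$ acts on $V_L$ and the $V_{L_x}$, compatibly with the vertex operators. The operators $\ex(z(0))$ constitute a maximal torus $\CC^{12}/L$ of $\Spin(\fa)$, and the eigenvalues of $\ex(z(0))$ on $\fa$ are the $\ex(\pm z_i)$. The central element $\zz:=\ex(\lambda_s(0))$ acts on $\vsn$ as the parity involution.

We use the following result, which is contained in Propositions 3.1 and 4.4 of \cite{DMC}. (See also \cite{Dun}.) An {\em $N=1$ element} is a vector of degree $3/2$ whose modes extend the Virasoro action to an action of the Neveu--Schwarz algebra.

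\begin{theorem}[\cite{Dun,DMC}]\label{thm:susy}
The inclusion $\Co_0<\SO(\fa)$ lifts uniquely to a homomorphism $g\mapsto\wh g$ into $\Spin(\fa)$. Label the two spinor cosets so that $\wh{-e}=\zz$. Then $\vfn$ has an $N=1$ element $\nu\in V_{L_s}$ that is fixed by every $\wh g$.
\end{theorem}

Given $a,b\in\QQ^{12}$, say that $(a,b)$ {\em represents} a commuting pair $(g,h)$ in $\Co_0$ if there is an $x\in\Spin(\fa)$ such that
\begin{gather}\label{eqn:represents}
	x\wh gx^{-1}=\ex(a(0)),\qquad x\wh hx^{-1}=\ex(b(0)).
\end{gather}
In this situation call $(a,b)$ a {\em Conway pair}. Every commuting pair is represented. Indeed, $\Spin(\fa)$ is simply connected, so the centralizer of the semisimple element $\wh g$ is a connected reductive group \cite{Ste}. Hence $\wh h$ lies in a maximal torus of this centralizer. That torus contains $\wh g$, and is maximal in $\Spin(\fa)$.

If $(a,b)$ represents $(g,h)$ then $(ia+jb,ka+lb)$ represents $(g^ih^j,g^kh^l)$. So any two vectors in $\ZZ a+\ZZ b$ again form a Conway pair. In particular, $(a,b)\gamma:=(Aa+Cb,Ba+Db)$ represents $(g,h)\gamma$.

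\subsection{Twisted Modules}\label{sec:twisted}

Our convention is that on a module twisted by an automorphism $\theta$, the vertex operator of a vector $u$ with $\theta u=\ex(\alpha)u$ has exponents in $\alpha+\ZZ$.

Let $K$ be one of the self-dual lattices $L\cup L_c$ and $L\cup L_s$, and let $a\in\QQ^{12}$. Li's $\Delta$-operator \cite{Li} defines an equivalence between $V_K$-modules and $\ex(a(0))$-twisted $V_K$-modules, which carries $V_K$ to $V_{K+a}$. Since $V_K$ is its own unique irreducible module, $V_{K+a}$ is the unique irreducible $\ex(a(0))$-twisted module, up to isomorphism and reversal of parity.

For $g\in\Co_0$ we may therefore define $\vsnt(g)$ to be the irreducible $\zz\wh g$-twisted $\vsn$-module. If $h$ commutes with $g$, a {\em lift} of $h$ is an invertible operator $\tilde h$ on $\vsnt(g)$ that conjugates the vertex operator of $u$ to that of $\wh hu$, for all $u\in\vsn$. Lifts are unique up to scale by Schur's lemma. If $(a,b)$ represents $(g,h)$, then transport by the element $x$ of (\ref{eqn:represents}) identifies $\vsnt(g)$ with $V_{L_s+a}\oplus V_{L_v+a}$, and
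\begin{gather}\label{eqn:lift}
	\tilde h=\ex\big(b(0)-\tfrac12\lab a,b\rab\big)
\end{gather}
is a lift of finite order that preserves parity and degree. So the centralizer of $g$ acts projectively on $\vsnt(g)$, and (\ref{eqn:Zgh}) defines $Z_{g,h}$ up to a root of unity.

The next lemma is Witten's index argument \cite{Wit}. The case $a=0$ is essentially Lemma 4.8 of \cite{DMC}, and the constants that arise for general pairs are computed by machine in \cite{AOT}.

\begin{lemma}\label{lem:index}
If $(a,b)$ is a Conway pair then
\begin{gather}
	\tr_{V_{L_c+a}}\ex(b(0))q^{L(0)-1/2}-\tr_{V_{L_v+a}}\ex(b(0))q^{L(0)-1/2}
\end{gather}
is independent of $\tau$.
\end{lemma}
\begin{proof}
With $x$ as in (\ref{eqn:represents}), the $N=1$ element $x\nu\in V_{L_s}$ is fixed by $\ex(a(0))$ and $\ex(b(0))$. The parity involution of $\vfn$ is $\ex(\lambda_v(0))$, so $V_{L_c+a}\oplus V_{L_v+a}$ is a $\vfn$-module twisted by the product of the parity involution and $\ex(a(0))$. It is therefore a canonically-twisted module for the subalgebra generated by $x\nu$, and the modes $G(n)$ of $x\nu$ define an action of the Ramond algebra with central charge $12$. The operator $G(0)$ interchanges the two summands, commutes with $L(0)$ and $\ex(b(0))$, and satisfies $G(0)^2=L(0)-\frac12$. So it is invertible in every degree other than $\frac12$, and the contributions of these degrees cancel.
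\end{proof}

\section{Jacobi Forms}\label{sec:jacobi}

This section is independent of the Conway group. We fix notation in \S\ref{sec:notions}, prove the three-term identity in \S\ref{sec:identity}, and consider torsion points in \S\ref{sec:torsion}. Background on Jacobi forms may be found in \cite{EZ,Gri}.

\subsection{Fundamental Notions}\label{sec:notions}

Let $k$ and $m\ge0$ be integers. A {\em weak Jacobi form} of weight $k$ and index $m$ for $D_r$ is a holomorphic function $\phi$ on $\HH\times\CC^r$ such that
\begin{align}
	\phi\Big(\gamma\tau,\frac z{C\tau+D}\Big)&=(C\tau+D)^k\,\ex\Big(\frac{mCz^2}{2(C\tau+D)}\Big)\phi(\tau,z),\label{eqn:mod}\\
	\phi(\tau,z+\lambda\tau+\mu)&=\ex\big(-\tfrac m2\lambda^2\tau-m\lab\lambda,z\rab\big)\phi(\tau,z),\label{eqn:ell}
\end{align}
for $\gamma\in\SL_2(\ZZ)$ and $\lambda,\mu\in D_r$, and which has a Fourier expansion
\begin{gather}
	\phi=\sum_{n\ge0}\sum_{\lambda\in D_r^*}c_\phi(n,\lambda)q^ny^\lambda.
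\end{gather}
Call $\phi$ {\em symmetric} if it is invariant under permutations of the $z_i$. For $u\in\CC$ set
\begin{gather}\label{eqn:theta}
\begin{split}
	\vartheta(\tau,u)&:=\sum_{n\in\ZZ}(-1)^nq^{(n+1/2)^2/2}\,\ex\big((n+\tfrac12)u\big)\\
	&=2\ii\sin(\pi u)\,q^{1/8}\prod_{n>0}(1-q^n)(1-q^n\ex(u))(1-q^n\ex(-u)).
\end{split}
\end{gather}
This function has simple zeros at the points of $\ZZ\tau+\ZZ$ and no others. The product $\omega_r:=\prod_{i=1}^r\big(\vartheta(\tau,z_i)/\eta(\tau)^3\big)$ is a symmetric weak Jacobi form of weight $-r$ and index $1$ for $D_r$.

For Weyl group invariant forms the following bound is a consequence of Wirthm\"uller's structure theorem \cite{Wir}. We give a direct proof.

\begin{lemma}\label{lem:weight}
Let $\phi$ be a non-zero symmetric weak Jacobi form of weight $k$ and index $m$ for $D_r$. Then $k\ge-\max(r,4)\,m$. If $r\ge5$ and $k=-rm$, then $\phi$ is a constant multiple of $\omega_r^m$.
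\end{lemma}
\begin{proof}
If $m=0$ then $\phi$ does not depend on $z$, so it is a holomorphic modular form for $\SL_2(\ZZ)$ and both claims are clear. If $r=1$ then $D_1=2\ZZ$, and (\ref{eqn:ell}) shows that $\phi(\tau,\cdot)$ has $4m$ zeros modulo $2\ZZ\tau+2\ZZ$, unless it vanishes identically. So the first non-zero Taylor coefficient of $\phi$ at $z=0$ has order $j\le4m$. It is a holomorphic modular form of weight $k+j$, whence $k\ge-4m$.

For $r\ge2$ and $m\ge1$ we use induction on $r+m$. The restriction of $\phi$ to $z_r=0$ is a symmetric weak Jacobi form for $D_{r-1}$. If it is non-zero then $k\ge-\max(r-1,4)\,m$. This gives the bound, and excludes equality when $r\ge5$.

If the restriction is zero, then by symmetry and (\ref{eqn:ell}) the form $\phi$ vanishes whenever some $z_i$ lies in $\ZZ\tau+\ZZ$. Here we use that each coordinate maps $D_r$ onto $\ZZ$. So $\phi/\omega_r$ is holomorphic. It is bounded as $\Im(\tau)\to\infty$ for generic fixed $z$, so it is a symmetric weak Jacobi form of weight $k+r$ and index $m-1$. Both claims now follow from the inductive hypothesis.
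\end{proof}

From now on all Jacobi forms are for $L=D_{12}$. Write $\chi_x(\tau,z)$ for the function (\ref{eqn:char}) with $X=L_x$, write $\chi_0$ for that with $X=L$, and define
\begin{gather}
	Z:=\chi_s-\chi_v,\qquad W:=\chi_c-\chi_v,\qquad F:=\chi_s-\chi_c=Z-W.
\end{gather}
These are symmetric weak Jacobi forms of weight $0$ and index $1$. Indeed, only non-negative integer powers of $q$ occur, because the norms in the $L_x$ are odd. By Poisson summation, the transformation $(\tau,z)\mapsto(-1/\tau,z/\tau)$ takes $\chi_x$ to $\ex(z^2/2\tau)$ times $\chi_x+\frac12(\chi_0-\chi_v-\chi_s-\chi_c)$ for $x\in\{v,s,c\}$, and the second term cancels in a difference.

It is clear from (\ref{eqn:char}) that for $\phi\in\{Z,W,F\}$ the coefficients are integers, and
\begin{gather}\label{eqn:support}
	c_\phi(n,\lambda)\ne0\quad\Longrightarrow\quad\lambda^2\le2n+1.
\end{gather}
Setting $y_i:=\ex(z_i)$, the $q^0$ terms of $Z$ and $W$ are both $-\sum_i(y_i+y_i^{-1})$. Comparing (\ref{eqn:char}) with (\ref{eqn:theta}) we obtain
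\begin{gather}\label{eqn:Fprod}
	F=\prod_{i=1}^{12}\frac{\vartheta(\tau,z_i)}{\eta(\tau)}=\Delta\,\omega_{12}=q\,\Pi\prod_{i=1}^{12}(y_i^{1/2}-y_i^{-1/2}),
\end{gather}
where $\Delta:=\eta^{24}$ and $\Pi:=\prod_{n>0}\prod_{i}(1-q^ny_i)(1-q^ny_i^{-1})$.

\subsection{The Three-Term Identity}\label{sec:identity}

If $\phi$ is a weak Jacobi form of weight $0$ and index $1$, then
\begin{gather}\label{eqn:Vm}
	\phi|V_m:=\frac1m\sum_{jk=m}\sum_{l=0}^{k-1}\phi\Big(\frac{j\tau+l}k,jz\Big)
	=\sum_{jk=m}\frac1j\sum_{n,\lambda}c_\phi(kn,\lambda)q^{jn}y^{j\lambda}
\end{gather}
is a weak Jacobi form of weight $0$ and index $m$ (cf. \cite{EZ,Gri}). For a formal variable $p$ we set
\begin{gather}\label{eqn:Psi}
	\Psi_\phi:=\exp\Big(-\sum_{m>0}p^m\,\phi|V_m\Big)=\prod_{m>0}\prod_{n\ge0}\prod_{\lambda\in L^*}(1-p^mq^ny^\lambda)^{c_\phi(mn,\lambda)}.
\end{gather}
This is a power series in $p$ and $q$ over the group algebra of $L^*$. Its coefficient of $p^m$ is a weak Jacobi form of weight $0$ and index $m$.

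\begin{theorem}\label{thm:identity}
We have $\Psi_Z=\Psi_W-pF$.
\end{theorem}
\begin{proof}
Write $\Xi:=\Psi_Z-\Psi_W+pF=\sum_m\Xi_mp^m$. Each $\Xi_m$ is a symmetric weak Jacobi form of weight $0$ and index $m$. For $\phi\in\{Z,W\}$ our description of the $q^0$ term gives
\begin{gather}
	\frac{\Psi_\phi}{\Pi}=\prod_{\substack{m,n\ge0\\(m,n)\ne(0,0)}}\prod_{\lambda\in L^*}(1-p^mq^ny^\lambda)^{c_\phi(mn,\lambda)},
\end{gather}
which is unchanged when $p$ and $q$ are interchanged. The same holds for $pF/\Pi$ by (\ref{eqn:Fprod}), and hence for $\Xi/\Pi$.

Suppose that $\Xi\ne0$, and let $d$ be minimal such that $\Xi_d\ne0$. Then $\Xi/\Pi$ is divisible by $p^d$, so it is divisible by $q^d$, and so is $\Xi_d$. Thus $\Xi_d/\Delta^d$ is a symmetric weak Jacobi form of weight $-12d$ and index $d$. Lemma \ref{lem:weight} and (\ref{eqn:Fprod}) now show that $\Xi_d=cF^d$ for a constant $c\ne0$. Setting $x:=pqy^{\lambda_s}$, it follows that the monomial $x^d$ appears in $\Xi$ with coefficient $c$.

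We claim that no power of $x$ appears in $\Xi$. Define the {\em height} of $p^mq^ny^\lambda$ to be $3(m+n)-\sum_i\lambda_i$, so that $x$ has height zero. Suppose that $m>0$, $n\ge0$ and $\lambda^2\le2mn+1$. If $n=0$ then $\lambda$ is zero or a unit vector in $\ZZ^{12}$, and the height is positive. If $n>0$ then
\begin{gather}
	\Big(\sum_i\lambda_i\Big)^2\le12\lambda^2\le12(2mn+1)\le36mn\le9(m+n)^2,
\end{gather}
so the height is non-negative, and is zero only for $m=n=1$ and $\lambda=\lambda_s$. By (\ref{eqn:support}) this applies to the monomials in the factors of $\Psi_Z$ and $\Psi_W$, and to the monomials of $pF$. Now $c_Z(1,\lambda_s)=c_F(1,\lambda_s)=1$ and $c_W(1,\lambda_s)=0$. So the parts of height zero in $\Psi_Z$, $\Psi_W$ and $pF$ are $1-x$, $1$ and $x$, respectively, and the part of height zero in $\Xi$ vanishes. This proves the claim, and contradicts $c\ne0$.
\end{proof}

The use of the symmetry between $p$ and $q$ to bound a leading Fourier--Jacobi coefficient is a device of Aoki \cite{Aok}. Borcherds products for the $D_r$ lattices, and the resulting relations between Heegner divisors, are studied in \cite{LO,WW}.

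\subsection{Torsion Points}\label{sec:torsion}

Given $a,b\in\QQ^{12}$ and a weak Jacobi form $\phi$ of weight $0$ and index $m$, define
\begin{gather}
	\phi[a,b](\tau):=\ex\big(\tfrac m2\lab a,a\tau+b\rab\big)\,\phi(\tau,a\tau+b).
\end{gather}
The operation $\phi\mapsto\phi[a,b]$ respects products, and we apply it to series such as $\Psi_\phi$ coefficient by coefficient. The same formula, with $m=1$, gives
\begin{gather}\label{eqn:chiab}
	\chi_x[a,b]=\tr_{V_{L_x+a}}\ex\big(b(0)-\tfrac12\lab a,b\rab\big)q^{L(0)-1/2}.
\end{gather}

\begin{lemma}\label{lem:torsion}
Let $\phi$ be as above. Choose an integer $N>0$ with $Na,Nb\in L$, and set $M:=2N^2$.
\begin{enumerate}
\item We have $\phi[a,b](\gamma\tau)=\phi[(a,b)\gamma](\tau)$ for $\gamma\in\SL_2(\ZZ)$.
\item We have $\phi[a+\lambda,b+\mu]=\phi[a,b]$ for $\lambda,\mu\in2NL$, and $\phi[a,b]$ is invariant under $\Gamma(M)$.
\item If $\phi$ has index $1$ then for all $m>0$ we have
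\begin{gather}\label{eqn:eqhecke}
	(\phi|V_m)[a,b](\tau)=\frac1m\sum_{jk=m}\sum_{l=0}^{k-1}\phi[ka,jb-la]\Big(\frac{j\tau+l}k\Big).
\end{gather}
\end{enumerate}
\end{lemma}
\begin{proof}
Set $(a',b'):=(a,b)\gamma$ and $z':=a'\tau+b'$. Then $a\gamma\tau+b=z'/(C\tau+D)$ and $a+Cz'=(C\tau+D)a'$, so the first claim follows from (\ref{eqn:mod}). From (\ref{eqn:ell}) we obtain
\begin{gather}
	\phi[a+\lambda,b+\mu]=\ex\big(\tfrac m2(\lab a,\mu\rab-\lab\lambda,b\rab+\lab\lambda,\mu\rab)\big)\phi[a,b]
\end{gather}
for $\lambda,\mu\in L$, and the scalar is trivial for $\lambda,\mu\in2NL$. If $\gamma\in\Gamma(M)$ then $(a,b)\gamma$ is congruent to $(a,b)$ modulo $2NL$, which proves the second claim. The third follows from the identity $ka\cdot\frac{j\tau+l}k+jb-la=j(a\tau+b)$.
\end{proof}

The right-hand side of (\ref{eqn:eqhecke}) is an equivariant Hecke operator in the sense of \cite{Gan,Car1}. Working with vectors rather than group elements keeps track of all the phases.

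By (\ref{eqn:chiab}) and Lemma \ref{lem:torsion}, the functions $Z[a,b]$, $W[a,b]$ and $F[a,b]$ are modular functions for $\Gamma(M)$, holomorphic on $\HH$ and meromorphic at the cusps. The last is a product of Siegel functions,
\begin{gather}\label{eqn:siegel}
	F[a,b]=\prod_{i=1}^{12}S[a_i,b_i],\qquad
	S[\alpha,\beta](\tau):=\ex\big(\tfrac12\alpha(\alpha\tau+\beta)\big)\frac{\vartheta(\tau,\alpha\tau+\beta)}{\eta(\tau)}.
\end{gather}
These satisfy $S[-\alpha,-\beta]=-S[\alpha,\beta]$, and for $k,l\in\ZZ$ we have
\begin{gather}\label{eqn:siegelshift}
	S[\alpha+k,\beta+l]=(-1)^{k+l+kl}\,\ex\big(\tfrac12(\alpha l-\beta k)\big)S[\alpha,\beta].
\end{gather}
If $(\alpha,\beta)\in\ZZ^2$ then $S[\alpha,\beta]=0$. Otherwise (\ref{eqn:theta}) shows that $S[\alpha,\beta]$ has no zeros on $\HH$, and that its leading exponent in $q$ is $\frac12B_2(\{\alpha\})$, where $B_2(x):=x^2-x+\frac16$ and $\{\alpha\}$ is the fractional part of $\alpha$.

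\section{Moonshine}\label{sec:moon}

We now combine the two preceding sections. We derive a product formula in \S\ref{sec:replication}, and study eta products in \S\ref{sec:eta}. The main results are proved in \S\ref{sec:moduli}, and fields of definition are considered in \S\ref{sec:coeffs}.

Throughout, $(a,b)$ is a Conway pair representing $(g,h)$, and $M$ is as in Lemma \ref{lem:torsion}. By (\ref{eqn:chiab}) we have $Z_{g,h}=Z[a,b]$ for the lift (\ref{eqn:lift}).

\subsection{Replication}\label{sec:replication}

According to Lemma \ref{lem:index} and (\ref{eqn:chiab}), the function $w:=W[a,b]$ is constant, so
\begin{gather}\label{eqn:ZF}
	Z[a,b]=F[a,b]+w.
\end{gather}
Every pair $(ka,jb-la)$ in (\ref{eqn:eqhecke}) is also a Conway pair, so the $(W|V_m)[a,b]$ are constant too. We may therefore define formal series with complex coefficients by setting
\begin{gather}\label{eqn:Pt}
	P(p):=\Psi_W[a,b]=1-wp+O(p^2),\qquad t(p):=\frac{P(p)}p+w=p^{-1}+O(p).
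\end{gather}

\begin{proposition}\label{prop:replication}
The series $P$ and $t$ are unchanged when $(a,b)$ is replaced by $(a,b)\gamma$, for $\gamma\in\SL_2(\ZZ)$, and we have
\begin{gather}\label{eqn:replication}
	p^{-1}\Psi_Z[a,b]=t(p)-Z[a,b](\tau).
\end{gather}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:torsion} we have $(W|V_m)[(a,b)\gamma](\tau)=(W|V_m)[a,b](\gamma\tau)$, and this is the constant $(W|V_m)[a,b]$. This proves the first claim. Theorem \ref{thm:identity} gives $\Psi_Z[a,b]=P(p)-pF[a,b]$, which is (\ref{eqn:replication}) in view of (\ref{eqn:ZF}).
\end{proof}

The product form of the left-hand side of (\ref{eqn:replication}) determines the expansion of $Z[a,b]$ at a pole.

\begin{lemma}\label{lem:pole}
Suppose that $Z[a,b]$ has a pole at the infinite cusp. Then $t(p)$ converges for $0<|p|<1$, and there are rational numbers $\kappa>0$ and $\kappa'$ such that
\begin{gather}
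	Z[a,b](\tau)=t\big(\ex(\kappa\tau+\kappa')\big).
\end{gather}
\end{lemma}
\begin{proof}
Set $\OO:=\CC[[q^{1/M}]]$, and regard $f:=F[a,b]$ as an element of the field $\OO[q^{-1}]$. Specializing the product (\ref{eqn:Psi}) we obtain
\begin{gather}\label{eqn:specprod}
	P(p)-pf=\prod_{m>0}\prod_{n\ge0}\prod_{\lambda\in L^*}(1-\xi p^mq^{\epsilon})^{c_Z(mn,\lambda)},
\end{gather}
where the root of unity $\xi$ and the exponent $\epsilon\in\frac1M\ZZ$ depend on $(m,n,\lambda)$, and are given by
\begin{gather}
	\xi=\ex\big(\lab\lambda,b\rab+\tfrac m2\lab a,b\rab\big),\qquad \epsilon=n+\lab\lambda,a\rab+\tfrac m2a^2.
\end{gather}
Observe that
\begin{gather}
	2m\epsilon+1=(2mn+1-\lambda^2)+(\lambda+ma)^2.
\end{gather}
For a non-trivial factor of (\ref{eqn:specprod}) both terms on the right are non-negative, by (\ref{eqn:support}). So for each $m$ there are only finitely many non-trivial factors with $\epsilon$ below a given bound, and (\ref{eqn:specprod}) is an identity of power series in $p$ over $\OO[q^{-1}]$. Also $\epsilon\ge-\frac1{2m}$, so $\epsilon<0$ implies $m\le M/2$. Thus only finitely many non-trivial factors have $\epsilon<0$.

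Collecting these factors according to the sign of $c_Z(mn,\lambda)$, we rewrite (\ref{eqn:specprod}) as
\begin{gather}\label{eqn:RRU}
	R_-(p)\,\big(P(p)-pf\big)=R_+(p)\,U(p).
\end{gather}
Here $R_+$ and $R_-$ are finite products of terms $1-\xi p^mq^\epsilon$ with $\epsilon<0$, and $U\in1+p\,\OO[[p]]$. This is an identity in the ring $\OO[[p]][q^{-1}]$, so we may substitute for $p$ any element of the maximal ideal of $\OO$.

By hypothesis $1/f$ lies in that ideal. The series $p/P(p)=p+O(p^2)$ is invertible under composition, so there is a non-zero $p_0$ in the maximal ideal with $p_0/P(p_0)=1/f$. Substitute $p_0$ in (\ref{eqn:RRU}). The left-hand side vanishes and $U(p_0)$ is a unit, so $R_+(p_0)=0$. That is, $p_0^m=\xi^{-1}q^{-\epsilon}$ for one of the factors of $R_+$. Hence $p_0=\ex(\kappa')q^\kappa$, where $\kappa=-\epsilon/m>0$ and $\kappa'\in\QQ$. Finally, $t(p_0)=f+w=Z[a,b]$. Since the Fourier series of $Z[a,b]$ converges on $\HH$, the series $t$ converges on the punctured unit disc.
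\end{proof}

\subsection{Eta Products}\label{sec:eta}

The joint eigenvalues of $g$ and $h$ on $\fa$ are the pairs $(\ex(a_i),\ex(b_i))$ and their inverses. So by (\ref{eqn:siegel}), the function $F[a,b]$ vanishes identically if $g$ and $h$ have a common non-zero fixed vector, and has no zeros on $\HH$ otherwise.

\begin{lemma}\label{lem:order}
If $g$ and $h$ have no common non-zero fixed vector, then for $\gamma$ as in (\ref{eqn:action}) the leading exponent in $q$ of $F[a,b](\gamma\tau)$ is $E(g^Ah^C)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:torsion} we may assume that $\gamma$ is the identity. The leading exponent is $\frac12\sum_iB_2(\{a_i\})$. This is the sum of $\frac14B_2(\{\alpha\})$ over the $24$ eigenvalues $\ex(\alpha)$ of $g$. Since $\sum_{j=0}^{m-1}B_2(j/m)=\frac1{6m}$, it equals $E(g)$.
\end{proof}

Next we identify the $24$th power of $F[a,b]$. Let $(j,k)\in\ZZ^2$ act on $\LL\otimes_\ZZ\QQ$ as $g^jh^k$. By M\"obius inversion this representation is uniquely a finite integral combination $\sum_Hk_H\,\QQ[\ZZ^2/H]$ of permutation representations, where $H$ runs over the subgroups with finite cyclic quotient. The space of common fixed vectors has dimension $\sum_Hk_H$. Regard $\Delta$ as a function of lattices in $\CC$, homogeneous of degree $-12$, and set
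\begin{gather}
	\Delta_H(\tau):=\Delta\big(\{j-k\tau\mid(j,k)\in H\}\big),\qquad\Delta_{g,h}:=\prod_H\Delta_H^{k_H}.
\end{gather}
Then $\Delta_{g,h}$ depends only on the conjugacy class of $(g,h)$. (Cf. \cite{Mas90} for products of this kind.)

\begin{lemma}\label{lem:24}
If $g$ and $h$ have no common non-zero fixed vector, then there is a constant $c\ne0$ such that $F[(a,b)\gamma]^{24}=c\,\Delta_{(g,h)\gamma}$ for all $\gamma\in\SL_2(\ZZ)$.
\end{lemma}
\begin{proof}
Treating elements of $\ZZ^2$ as columns, we have $\Delta_H(\gamma\tau)=(C\tau+D)^{12}\Delta_{\gamma^{-1}H}(\tau)$. The representation attached to $(g,h)\gamma$ is $\sum_Hk_H\,\QQ[\ZZ^2/\gamma^{-1}H]$, and $\sum_Hk_H=0$. So $\Delta_{g,h}(\gamma\tau)=\Delta_{(g,h)\gamma}(\tau)$.

Each $H$ has a basis $(m,0)$, $(l,n)$ with $m,n>0$. Then $\Delta_H(\tau)=m^{-12}\Delta(\frac{n\tau-l}m)$ has leading exponent $n/m$, while $(1,0)$ acts on $\ZZ^2/H$ with $n$ cycles of length $m$. Comparing with (\ref{eqn:E}) we see that $\Delta_{g,h}$ has leading exponent $24E(g)$. Applying this to every $(g,h)\gamma$, and using Lemma \ref{lem:order}, we find that the modular function $F[a,b]^{24}/\Delta_{g,h}$ has no zeros or poles on $\wh\HH$. So it is a non-zero constant, and the claim follows upon replacing $\tau$ with $\gamma\tau$.
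\end{proof}

Suppose now that the common fixed space is non-zero. Its dimension is $2r$, where $r$ is the cardinality of $I:=\{i\mid a_i,b_i\in\ZZ\}$. After adding vectors of $L$ to $a$ and $b$ we may assume that $a_i=b_i=0$ for $i\in I$. (If $r=12$ then $g=h=e$ and $a,b\in L$.) For $a',b'\in\ZZ a+\ZZ b$ define a function of weight $r$ by setting
\begin{gather}
	\eta[a',b']:=\eta^{2r}\prod_{i\notin I}S[a'_i,b'_i].
\end{gather}
Note that $\eta[a,b]\neq0$. The equivariant Hecke operators of weight $r$ are given by
\begin{gather}
	(T(m)\eta)[a,b](\tau):=\frac1m\sum_{jk=m}\sum_{l=0}^{k-1}j^r\,\eta[ka,jb-la]\Big(\frac{j\tau+l}k\Big).
\end{gather}

\begin{theorem}\label{thm:hecke}
Suppose that $g$ and $h$ have a common non-zero fixed vector, and write $p/P(p)=\sum_{m>0}\alpha_mp^m$. Then $(T(m)\eta)[a,b]=\alpha_m\,\eta[a,b]$ for all $m>0$.
\end{theorem}
\begin{proof}
Since $\Psi_F=\Psi_Z/\Psi_W$, Theorem \ref{thm:identity} may be written as $\Psi_F=1-pF/\Psi_W$. Replace $p$ with $p\,\ex(\frac12\lab a,a\tau+b\rab)$, and set $z_i=a_i\tau+b_i$ for $i\notin I$ and $z_i=u$ for $i\in I$. We have $\vartheta(\tau,u)=2\pi\ii u\,\eta(\tau)^3+O(u^3)$. So the computation that proves (\ref{eqn:eqhecke}) shows that $p^mF|V_m$ becomes
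\begin{gather}
	(2\pi\ii u)^r\,p^m\,(T(m)\eta)[a,b]+O(u^{r+1}),
\end{gather}
while $\Psi_W$ becomes $P(p)+O(u)$. As $r>0$, only the linear term of the exponential defining $\Psi_F$ contributes to the coefficient of $u^r$. Comparing these coefficients gives $\sum_mp^m(T(m)\eta)[a,b]=\eta[a,b]\,p/P(p)$.
\end{proof}

For example, take $g=e$ and $a=0$, and write $\eta_h=\sum_nc_h(n)q^n$. Then $\eta[0,jb]=C_j\eta_{h^j}$, where $C_j:=\prod_{i\notin I}2\ii\sin(\pi jb_i)$. Setting $q=0$ in (\ref{eqn:Psi}) shows that $\alpha_m=c_h(m)$. So Theorem \ref{thm:hecke} states that
\begin{gather}
	c_h(m)c_h(n)=\sum_{j\mid\gcd(m,n)}j^{r-1}\frac{C_j}{C_1}\,c_{h^j}\Big(\frac{mn}{j^2}\Big).
\end{gather}
In particular we recover, in a uniform way, the multiplicativity of $\eta_h$ for every $h\in\Co_0$ with a non-zero fixed vector (cf. \cite{Koi,Mar}).

\subsection{Principal Moduli}\label{sec:moduli}

We are ready to prove the main results.

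\begin{theorem}\label{thm:genuszero}
The function $Z_{g,h}$ is constant if $g$ and $h$ have a common non-zero fixed vector in $\LL$, or if $E(g^jh^k)=0$ for all coprime $j$ and $k$. In every other case it is a principal modulus for a genus zero group containing some $\Gamma(M)$, and $Z_{g,h}(\delta\tau)$ is a normalized principal modulus for some $\delta\in\GL_2^+(\QQ)$.
\end{theorem}
\begin{proof}
The statement is unaffected when $Z_{g,h}$ is multiplied by a root of unity, for we may compose $\delta$ with a rational translation. So we take $Z_{g,h}=Z[a,b]=F[a,b]+w$. If there is a common fixed vector then $F[a,b]=0$. Otherwise $F[a,b]$ has no zeros or poles on $\HH$, so it is constant exactly when its order at every cusp is zero. By Lemma \ref{lem:order} this is the stated condition on $E$.

Assume now that $Z[a,b]$ is not constant. It has a pole at some cusp. Replacing $(a,b)$ with some $(a,b)\gamma$, which conjugates the invariance group by an element of $\SL_2(\ZZ)$, we may assume that it has a pole at $\infty$. Let $\Gamma$ be its invariance group in $\SL_2(\RR)$. This is a closed subgroup, and it is discrete because a non-constant holomorphic function cannot be constant along a curve. It contains $\Gamma(M)$, which has finite covolume, so the index is finite and $\Gamma$ is commensurable with $\SL_2(\ZZ)$.

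Set $T(\tau):=t(\ex(\tau))$. Let $\gamma\in\SL_2(\ZZ)$ be any element such that $Z[a,b]$ has a pole at $\gamma\infty$. By Proposition \ref{prop:replication} the pair $(a,b)\gamma$ gives rise to the same series $t$. So Lemma \ref{lem:pole} furnishes an upper-triangular $\delta_\gamma\in\GL_2^+(\QQ)$ such that
\begin{gather}\label{eqn:poles}
	Z[a,b](\gamma\tau)=T(\delta_\gamma\tau).
\end{gather}
In particular $Z[a,b](\tau)=T(\delta_1\tau)$, where $\delta_1\tau=\kappa\tau+\kappa'$, say. It follows that $Z[a,b]$ is invariant under $\gamma\delta_\gamma^{-1}\delta_1$. Rescaled to have determinant one, this is an element of $\Gamma$ that maps $\infty$ to $\gamma\infty$. Hence $Z[a,b]$ has just one pole on $\Gamma\backslash\wh\HH$.

Now $Z[a,b]$ is a Laurent series in $q^\kappa$, and its leading term is a multiple of $q^{-\kappa}$. So the translations in $\Gamma$ are those by integer multiples of $1/\kappa$. Thus $q^\kappa$ is a local coordinate at the infinite cusp, and the pole is simple. A meromorphic function on a compact Riemann surface with a single simple pole is an isomorphism to the Riemann sphere. So $Z[a,b]$ is a principal modulus for $\Gamma$, and $Z[a,b](\delta_1^{-1}\tau)=T(\tau)=q^{-1}+O(q)$ is a normalized principal modulus for $\delta_1\Gamma\delta_1^{-1}$.
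\end{proof}

Since $E(e)=1$ and $E(-e)=-\frac12$, the cases $g=\pm e$ recover the genus zero results of \cite{DMC}.

For an example beyond these, regard $\LL$ as the complex Leech lattice (cf. Chapter 10 of \cite{CS}), and let $g$ be multiplication by $\ex(\frac13)$. Let $h$ be the diagonal automorphism defined by a word of the ternary Golay code in which $0$, $1$ and $-1$ occur six, three and three times, respectively. Then $E(g)=-\frac13$, and (\ref{eqn:siegel}) shows that $F[a,b]$ is proportional to $\eta(\tau/3)^3/\eta(3\tau)^3$. The constant term of $Z_{g,h}$ vanishes by Lemma \ref{lem:pole}, so $Z_{g,h}$ is proportional to
\begin{gather}
	\frac{\eta(\tau/3)^3}{\eta(3\tau)^3}+3,
\end{gather}
the classical principal modulus for $\Gamma(3)$.

The second alternative for constancy also occurs. Take three disjoint octads of the binary Golay code, and let $g$, $h$ and $gh$ be the sign changes on their complements. There is no common fixed vector. But each of these elements has $k_1=-8$ and $k_2=16$ in (\ref{eqn:E}), so $E$ vanishes on all three.

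\begin{theorem}\label{thm:main}
The lifts $\tilde h$ can be chosen so that the following hold for every commuting pair $(g,h)$ in $\Co_0$.
\begin{enumerate}
\item The function $Z_{g,h}$ depends only on the conjugacy class of $(g,h)$.
\item For $\gamma\in\SL_2(\ZZ)$ we have $Z_{g,h}(\gamma\tau)=\varepsilon Z_{(g,h)\gamma}(\tau)$ for some $\varepsilon$ with $\varepsilon^{24}=1$.
\item The function $Z_{g,h}$ is constant, or is a principal modulus for a genus zero group containing some $\Gamma(M)$.
\item The function $Z_{g,h}$ is a non-zero multiple of $T^s_e$ if and only if $(g,h)=(-e,e)$.
\end{enumerate}
\end{theorem}
\begin{proof}
In each $\SL_2(\ZZ)$-orbit of conjugacy classes of commuting pairs fix a pair $(g_0,h_0)$, and a Conway pair $(a_0,b_0)$ that represents it. For each class in the orbit fix an element $\gamma_0\in\SL_2(\ZZ)$ such that $(g_0,h_0)\gamma_0$ lies in that class. Then $(a_0,b_0)\gamma_0$ represents every pair $(g,h)$ in the class, and we use the corresponding lift (\ref{eqn:lift}), with a sign if necessary to match the chosen parity on $\vsnt(g)$. Thus $Z_{g,h}=Z[(a_0,b_0)\gamma_0]$. The first statement holds by construction, and the third is Theorem \ref{thm:genuszero}.

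For the second, Lemma \ref{lem:torsion} shows that the two functions to be compared are $Z[(a_0,b_0)\gamma_1]$ and $Z[(a_0,b_0)\gamma_2]$, where $(g_0,h_0)\gamma_1$ and $(g_0,h_0)\gamma_2$ are conjugate. If $Z[a_0,b_0]$ is constant then they are equal. Suppose that it is not. The two Conway pairs represent the same commuting pair, so the two functions have a constant ratio $\varepsilon$, by the uniqueness of lifts. By Lemma \ref{lem:24}, the ratio of $F[(a_0,b_0)\gamma_1]$ to $F[(a_0,b_0)\gamma_2]$ is a $24$th root of unity. Differentiating (\ref{eqn:ZF}) with respect to $\tau$ we see that the two ratios coincide.

Finally, suppose that $Z_{g,h}$ is a non-zero multiple of $T^s_e=q^{-1/2}+O(q^{1/2})$. Then $F[a,b]$ has leading exponent $\frac12\sum_iB_2(\{a_i\})=-\frac12$. The minimum of $B_2$ is $-\frac1{12}$, attained only at $\frac12$, so $g=-e$. Thus $Z_{g,h}$ is a multiple of $T^s_h$, and comparison of leading terms gives $T^s_h=T^s_e$. Each homogeneous subspace of $\vsn$ is purely even or purely odd, so $h$ acts trivially on $\vsn$, and $h=e$ because the action is faithful. The converse is clear.
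\end{proof}

\subsection{Fourier Coefficients}\label{sec:coeffs}

We conclude with the field of definition of the principal moduli. Here we use the fact that the Leech lattice is self-dual.

\begin{theorem}\label{thm:galois}
Suppose that $Z_{g,h}$ is not constant. Then there are a root of unity $\zeta$ and an element $\delta\in\GL_2^+(\QQ)$ such that $\zeta Z_{g,h}(\delta\tau)$ is a normalized principal modulus with coefficients in a compositum of quadratic fields. If $Z_{g,h}$ has a pole at the infinite cusp then $\delta$ may be taken to be upper-triangular.
\end{theorem}
\begin{proof}
We may assume that $Z_{g,h}=Z[a,b]$ has a pole at $\infty$, so that there is no common fixed vector. Below, $M'$ denotes a sufficiently divisible positive integer, $d$ is any integer prime to $M'$, and $\sigma_d$ is the automorphism of $\QQ(\ex(1/M'))$ that raises roots of unity to the $d$th power.

Since $g$ and $h$ are defined over $\QQ$, the multiset of the $24$ points $\pm(a_i,b_i)$ in $(\QQ/\ZZ)^2$ is stable under multiplication by $d$. By (\ref{eqn:siegel}) and (\ref{eqn:siegelshift}), it follows that $F[a,b]$ is a root of unity times a function $F[a',b']$ which is a product of {\em blocks}
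\begin{gather}\label{eqn:block}
	\prod_{\substack{0<j\le n/2\\ \gcd(j,n)=1}}S\Big[\frac{jk}n,\frac{jl}n\Big],\qquad n\ge2,\quad\gcd(k,l)=1.
\end{gather}
A block with $n>2$ corresponds to an irreducible summand of $\LL\otimes_\ZZ\QQ$ on which $g$ and $h$ generate a cyclic group of order $n$.

As a function of $j\in\ZZ$ the factor in (\ref{eqn:block}) is odd, and by (\ref{eqn:siegelshift}) it changes sign under $j\mapsto j+n$. The same is true of $\ex(j/2n)-\ex(-j/2n)$. Let $\rho$ be the product of these twelve numbers, one for each factor of each block. Then
\begin{gather}\label{eqn:sign}
	F[da',db']=\frac{\sigma_d(\rho)}{\rho}F[a',b'].
\end{gather}
The number $\rho$ is real. A block contributes $2$ to $|\rho|$ if $n=2$, contributes $\sqrt\ell$ if $n>2$ is a power of a prime $\ell$, and contributes $1$ otherwise.

We claim that for each odd prime $\ell$, the number of blocks with $n$ a power of $\ell$ is even. The corresponding summands, which we may take to be mutually orthogonal, span the fixed space of the prime-to-$\ell$ part of the group generated by $g$ and $h$. Orthogonal projection onto this space is given by averaging, so it is defined over $\ZZ_{(\ell)}$. Since $\LL$ is self-dual, the determinant of this quadratic space has even valuation at $\ell$. On the other hand, let $x$ generate the cyclic group acting on one of the summands. Then $x-x^{-1}$ is skew-adjoint with determinant $\ell$. A skew-symmetric matrix has square determinant, so the determinant of the summand is $\ell$ modulo squares. This proves the claim.

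Thus $\rho$ lies in $\QQ$ or $\sqrt2\,\QQ$. Set $f:=F[a',b']$ in the first case, and $f:=\ex(\frac1{16})F[a',b']$ in the second. Let $\sigma:=\sigma_{d^2}$ act on Fourier coefficients, and choose $\gamma\in\SL_2(\ZZ)$ congruent to $\operatorname{diag}(d^{-1},d)$ modulo $M'$. By (\ref{eqn:chiab}) and Lemma \ref{lem:torsion} we have
\begin{gather}
	F[a',b']^\sigma(\tau)=F[a',d^2b'](\tau)=F[da',db'](\gamma\tau).
\end{gather}
Since $\sigma_d(\sqrt2)/\sqrt2=\ex((d^2-1)/16)=\pm1$, we conclude from (\ref{eqn:sign}) that $f^\sigma(\tau)=f(\gamma\tau)$ in both cases. In particular $f(\gamma\tau)$ has a pole at $\infty$.

Write $f=\zeta F[a,b]$, and set $Q(p):=P(\zeta p)/p$. By (\ref{eqn:poles}) we have $f(\tau)=Q(p_1)$ and $f(\gamma\tau)=Q(p_2)$, where each $p_i$ is a root of unity times a positive power of $q$. So $Q^\sigma(p_1^\sigma)=Q(p_2)$. Comparing leading terms gives $p_1^\sigma=p_2$, and then $Q^\sigma=Q$. So the coefficients of $Q$ are fixed by all the squares in the Galois group of a cyclotomic field, which means that they lie in a compositum of quadratic fields. Finally, $\zeta Z[a,b]=Q(p_1)+\zeta w$, and $-\zeta w$ is the constant term of $Q$. It remains to choose the upper-triangular $\delta$ that transforms $p_1$ into $q$.
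\end{proof}

\end{document}
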